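# $d$-gonality of $X_0(N)$ and the constant 72

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\psi(N)$ be the index of $\Gamma_0(N)$. We show that if $X_0(N)$ has a map of degree $d$ to $\mathbb P^1$ over $\mathbb C$ and $576\nmid N$, then $\psi(N)\le 72d$. The constant is optimal: when $N$ is an odd multiple of $864$, the gonality of $X_0(N)$ equals $\psi(N)/72$. As a corollary, a cyclic isogeny of a non-isotrivial elliptic curve over the function field of a $d$-gonal complex curve has degree less than $60d$.

## §0 Introduction

Let $N$ be a positive integer, let $X_0(N)_{\mathbb C}$ be the compact modular curve attached to $\Gamma_0(N)$, and put
$$\psi(N)=[SL_2(\mathbb Z):\Gamma_0(N)]=N\prod_{p\mid N}(1+1/p).$$
A curve is *$d$-gonal* if it has a finite morphism of degree $d$ to $\mathbb P^1$. The least such $d$ is its *gonality*.

Nguyen and Saito [N-S] proved that if $X_0(N)_{\mathbb C}$ is $d$-gonal with $d\ge3$, then
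$$N\le(48(d-1)^2+35)(36(d-1)^2+47).$$
Abramovich [A] obtained the linear bound $\psi(N)\le\frac{800}{7}d$ by a spectral method (see also Zograf [Z]). The Kim–Sarnak estimate [Ki] lowers the constant to $32768/325\approx100.8$, and Selberg's eigenvalue conjecture would lower it to $96$. This leaves the following problem.

**Problem 0.1.** *What is the least constant $c$ such that $\psi(N)\le cd$ whenever $X_0(N)_{\mathbb C}$ is $d$-gonal?*

Our main theorem answers it for the levels not divisible by $576$.

**Theorem 0.2** (cf. Theorem 3.3 and Proposition 3.4). *If $X_0(N)_{\mathbb C}$ is $d$-gonal, then*
$$\psi(N)\le\begin{cases}60d&\text{if }144\nmid N,\\ 72d&\text{if }576\nmid N,\\ 78d&\text{if }14400\nmid N.\end{cases}\tag{0.1}$$
*If $864\mid N$, then $X_0(N)$ has a function of degree $\psi(N)/72$ defined over $\mathbb Q$. Hence, for every odd multiple $N$ of $864$, the gonality of $X_0(N)$ over both $\mathbb C$ and $\mathbb Q$ is exactly $\psi(N)/72$.*

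We expect that $c=72$, but we do not prove $\psi(N)\le72d$ when $576\mid N$. The following application has no restriction on $N$.

**Theorem 0.3** (cf. Theorem 4.1). *Let $C$ be a $d$-gonal complex curve and $E$ an elliptic curve over $\mathbb C(C)$ with non-constant $j$-invariant. If $E$ has a cyclic subgroup of order $N$ defined over $\mathbb C(C)$, then $N<60d$.*

The paper is organized as follows. In §1 we prove two lemmas on germs of plane curves. A map to $\mathbb P^1$ may be defined only over a highly ramified extension of a $p$-adic field. In §2 we nevertheless specialize it to the non-reduced fibre of a fixed regular model, and show that the components along which it degenerates contribute to its degree through their self-intersection. In §3 we apply this to the Katz–Mazur models and count zeros at supersingular points. The constant $72$ comes from level $\Gamma_0(32)$ in characteristic $2$. In §4 we deduce Theorem 0.3. One configuration in §3 cannot be excluded by that count, and it is treated in §5.

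We now indicate what we take from earlier work. The use of supersingular points is due to Ogg [O]. His argument gives $\psi(N)\le 12\frac{p^2+1}{p-1}d$ for maps defined over $\mathbb Q$ and primes $p\nmid N$. Comparing a function with its pull-back by Frobenius, which avoids descending the map, is the simplest case of the method of Stöhr and Voloch [S-V]. The kernel bundle of §2 is modelled on that of Lazarsfeld [La]. The extremal function is a rescaled double eta quotient in the sense of Enge and Schertz [E-S].

The number $72$ is also the ratio of index to degree for Weber's function. Bröker and Stevenhagen [B-S] record it as the largest ratio known for a modular function. Theorem 3.3 shows that it is the maximum among functions on $\Gamma_0(32)\cap\Gamma(m)$ with $m$ odd, although this class does not contain Weber's function itself. For exact gonalities at individual levels see [N-O] and [Or], and for positive characteristic see [P].

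## §1 Some results on curve germs

Let $k$ be an algebraically closed field and $R=k[[x,y]]$. Let $D=\sum m_jc_j$ be an effective divisor of $\operatorname{Spec}R$ with smooth branches $c_j$. We write $\mathcal O_D$ for its ring and $Q(D)$ for the total ring of fractions. If $g\in Q(D)$ is non-zero on every branch, we put $\operatorname{ord}_Dg=\sum m_j\operatorname{ord}_{c_j}g$. An element of $R$ which is zero in $Q(D)$ is divisible by the equation of $D$.

In this section $f\in Q(D)$, and $J\subset R$ is an ideal of finite colength $n$ with $Jf\subset\mathcal O_D$. We let $U,V\le D$ be effective divisors without common branch, with equations $u,v$.

**Lemma 1.1.** *Suppose that $f=\varphi$ on $U$, where $\varphi\in R$.*

1. *If $f-\varphi$ is non-zero on every branch of $V$, then $\operatorname{ord}_V(f-\varphi)+n\ge U\cdot V$.*
2. *If $f=\varphi'$ on $V$, where $\varphi'\in R$, then $J(\varphi'-\varphi)\subset(u,v)$.*

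*Proof.* For $a\in J$, the element $a(f-\varphi)$ of $\mathcal O_D$ is a multiple of $u$. In case 2, $a(f-\varphi')$ is likewise a multiple of $v$, and we subtract.

In case 1, put $w=u/(f-\varphi)\in Q(V)$. Then $J\mathcal O_V\subset M:=\mathcal O_V\cap w\mathcal O_V$. Hence
$$n\ge\operatorname{length}(\mathcal O_V/M)-\operatorname{length}(w\mathcal O_V/M)=\operatorname{ord}_Vw.\qquad\square$$

Taking $U=0$, we see that $n$ is at least $m_j$ times the pole order of $f$ on $c_j$.

**Lemma 1.2.** *Suppose that $U$ consists of $a$ reduced branches tangent to $x=0$, and $V$ of $b$ reduced branches tangent to $y=0$. Suppose that $f=\alpha(y)$ on $U$ and $f=\beta(x)$ on $V$, for power series $\alpha,\beta$. If $\xi=\beta(x)-\alpha(y)$ has order $e<\infty$ in $R$, then*
$$n\ge ab-e\max(a,b).$$

*Proof.* The ring $R/(u,v)$ has length $ab$. By Lemma 1.1, the ideal generated in it by $\xi$ has length at most $n$. It therefore suffices to show that $R/(u,v,\xi)$ has length at most $e\max(a,b)$. This is clear if $e=0$. Otherwise $\alpha-\alpha(0)$ or $\beta-\beta(0)$ has order $e$, and accordingly $\operatorname{ord}_U\xi=ae$ or $\operatorname{ord}_V\xi=be$. $\square$

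## §2 Specialization theorem

Let $W$ be a complete discrete valuation ring with residue field $k$ and fraction field $K_0$. Let $\mathcal Y$ be a regular, projective, flat curve over $W$, with smooth geometrically connected generic fibre $Y$ and special fibre $Z=\sum m_jc_j$. We assume that all $m_j\le2$.

Let $K/K_0$ be a finite extension, with ring of integers $O$ and uniformizer $\varpi$. The scheme $\mathcal Y_O$ is integral and Cohen–Macaulay with special fibre $Z$, but it need not be normal. We call $f\in K(Y)$ *regular along $c_j$* if it lies in the local ring of $\mathcal Y_O$ at the generic point of $c_j$. A *general substitution* is the replacement of $f$ by $1/(f-\lambda)$, where $\lambda\in O$ avoids finitely many residue classes.

**Theorem 2.1.** *Let $f\in K(Y)$ have degree $d\geq 1$. There is a decomposition $Z=D+2H$ into effective divisors with the following property. After a general substitution, $f$ is regular along the components of $D$, and its reduction $\bar f$ on $D$ satisfies*
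$$d\ \ge\ -H^2+\sum_{P\in D}n_P,\tag{2.1}$$
*where $n_P$ is the colength of the ideal $\{a\in\mathcal O_{D,P}: a\bar f\in\mathcal O_{D,P}\}$.*

*Proof.* Let $\mathcal G\subset K(Y)$ be the $\mathcal O_{\mathcal Y_O}$-module generated by $1$ and $f$. It is flat over $O$, and its generic fibre is invertible of degree $d$. Hence
$$\chi(\mathcal G/\varpi\mathcal G)=d+\chi(\mathcal O_Z).$$
At the generic point of $c_j$ the module $\mathcal G/\mathcal O_{\mathcal Y_O}$ has finite length, so $\mathcal G/\varpi\mathcal G$ has length $m_j$ there.

Let $\mathcal L$ be the quotient of $\mathcal G/\varpi\mathcal G$ by its largest subsheaf of finite length. We regard it as a sheaf on the regular surface $\mathcal Y$. The two generators give an exact sequence
$$0\to\mathcal E\to\mathcal O_{\mathcal Y}^2\to\mathcal L\to0 .$$
By the Auslander–Buchsbaum formula $\mathcal E$ is locally free of rank two. The determinant of $\mathcal E\to\mathcal O_{\mathcal Y}^2$ has divisor $Z$.

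Let $H$ be the largest effective divisor with $\mathcal E\subset\mathcal O_{\mathcal Y}(-H)^2$. The determinant of $\mathcal E(H)\to\mathcal O_{\mathcal Y}^2$ has divisor $D=Z-2H$. The cokernel $\mathcal L'$ of this map is therefore an $\mathcal O_D$-module without non-zero subsheaves of finite length. We have an exact sequence
$$0\to\mathcal L'(-H)\to\mathcal L\to\mathcal O_H^2\to0,$$
and the two formulas
$$\chi(\mathcal L)=\chi(\mathcal L')-H\cdot D+2\chi(\mathcal O_H),$$
$$\chi(\mathcal O_Z)=\chi(\mathcal O_D)+2\chi(\mathcal O_H)-H^2-2H\cdot D .$$
Since $H\cdot Z=0$, we have $H\cdot D=-2H^2$. Thus
$$d\ge\chi(\mathcal L)-\chi(\mathcal O_Z)=\chi(\mathcal L')-\chi(\mathcal O_D)-H^2 .$$

As $m_j\le2$, the divisors $D$ and $H$ have no common component. At each generic point of $D$ the module $\mathcal L$ is cyclic, by the maximality of $H$. By Nakayama's lemma $f-\lambda$ generates $\mathcal G$ there for general $\lambda$. Dividing by $f-\lambda$, we may assume that $1$ generates. Then $f$ is regular along $D$, and $\mathcal L'=\mathcal O_D+\mathcal O_D\bar f$. So $\chi(\mathcal L')-\chi(\mathcal O_D)=\sum n_P$. $\square$

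## §3 $d$-gonality of modular curves

Let $p$ be a prime, $k=\overline{\mathbb F}_p$, and $W$ the ring of Witt vectors of $k$. Fix $m\ge5$ prime to $p$. Let $\mathcal X$ be the smooth model of $X=X_1(m)$ over $W$, and let $\mu_m$ be its degree over the $j$-line.

Let $\mathcal Y_r$ be the compactified moduli scheme of triples $(E,P,G)$, where $P$ is a point of order $m$ and $G$ is a cyclic subgroup scheme of order $p^r$. Write $Y_r$ for its generic fibre. There are two finite maps $x,y:\mathcal Y_r\to\mathcal X$, sending a triple to $(E,P)$ and to $(E/G,P\bmod G)$.

We use the following facts. See [K-M, 6.6.1, 12.4.5, 13.4.7] and, for the cusps, [Ed, §1] and [Č].

- $\mathcal Y_r$ is regular, with special fibre $Z=\sum_{j=0}^r m_jc_j$. Here $m_j=\phi(p^{\min(j,r-j)})$, with $\phi$ Euler's function. At an ordinary point of $c_j$ the connected part of $G$ has order $p^j$.
- If $2j<r$, then $y$ maps $c_j$ isomorphically onto $\mathcal X_k$, and $x$ is purely inseparable of degree $p^{r-2j}$ on $c_j$. We call these the *left* components. On the *right* components, where $2j>r$, the map $x$ is an isomorphism and $y$ is purely inseparable of degree $p^{2j-r}$.
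- The set $S$ of supersingular points of $Z$ is mapped bijectively onto that of $\mathcal X_k$ by both $x$ and $y$. It has $h=(p-1)\mu_m/12$ elements. Every $c_j$ contains $S$, and the $c_j$ are disjoint outside $S$.
- The completed local ring at $s\in S$ is a quotient of $W[[x,y]]$ by one equation. Here $x,y$ also denote the pull-backs of local parameters of $\mathcal X$.

Thus, at each $s\in S$, two left components $c_i,c_j$ with $i<j$ have intersection number $p^{r-2j}$. A left and a right component have intersection number $1$. The Atkin–Lehner automorphism exchanges $c_j$ with $c_{r-j}$, and exchanges $x$ with $y$ up to a diamond operator. So every statement below has a mirror image.

We identify left components with $\mathcal X_k$ by $y$, and right components by $x$. For $g\in k(X)$ we put $\delta(g)=\deg(g)/h$. We write $\langle\,\cdot\,\rangle$ for the average over $s\in S$, and we put $\kappa=(p+1)/(p^2+1)$.

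In the rest of this section $r$ is odd. Then $x=F(y)$ on $c_{(r-1)/2}$ and $y=F'(x)$ on $c_{(r+1)/2}$, where $F,F'$ are purely inseparable endomorphisms of $\mathcal X_k$ of degree $p$.

**Lemma 3.1.** *Let $\alpha,\beta\in k(X)$ be finite at the supersingular points and not both constant. Let $e_s$ be the order of $\beta(x)-\alpha(y)\in k[[x,y]]$ at $s$.*

1. *If $\alpha\ne\beta\circ F$, then $\delta(\alpha)+p\,\delta(\beta)\ge\langle e_s\rangle$. If $\beta\ne\alpha\circ F'$, then $p\,\delta(\alpha)+\delta(\beta)\ge\langle e_s\rangle$.*
2. *If $\alpha=\beta\circ F$, then every $e_s\ge1$ and $(p^2+1)\delta(\beta)\ge\langle e_s\rangle$. In particular $\delta(g)\ge1/(p^2+1)$ for every non-constant $g$.*
3. *In all cases $\delta(\alpha)+\delta(\beta)\ge\kappa\langle e_s\rangle$.*

*Proof.* The restriction of $\beta(x)-\alpha(y)$ to $c_{(r-1)/2}$ is $\beta\circ F-\alpha$. It has degree at most $\deg\alpha+p\deg\beta$ and order at least $e_s$ at each $s$. This and its mirror image give 1.

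In case 2 we have $\deg\alpha=p\deg\beta>0$. So $\beta\ne\alpha\circ F'$, and the second inequality of 1 applies.

Assertion 3 follows from 2 or its mirror image if one of them applies. Otherwise we add the two inequalities of 1 and use $2/(p+1)\ge\kappa$. $\square$

**Proposition 3.2.** *Suppose that $Y_r$ is $d$-gonal over $\overline{K}_0$.*

1. *If $r=1$, then $d\ge\kappa h$.*
2. *If $p=2$ and $r=3$, then $d\ge12h/5$.*
3. *If $p=2$ and $r=5$, then $d\ge8h$.*

*Proof.* Let $f\in K(Y_r)$ have degree $d$, with $K/K_0$ finite. We call $f$ *normalized* if it has non-constant reduction on $c_0$ or on $c_r$. This can be arranged. Indeed $m_0=1$, so the elements of $K+Kf$ which are regular along $c_0$ form a lattice whose reduction embeds in $k(c_0)$. We replace $f$ by the second member of a basis of this lattice beginning with $1$.

Apply Theorem 2.1. For $c_j\subset D$ let $f_j\in k(X)$ be the restriction of $\bar f$ to the reduced curve $c_j$. As the substitution is general, the $f_j$ are finite on $S$. By the remark after Lemma 1.1, (2.1) gives
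$$d/h\ \ge\ -H^2/h+\sum_{c_j\subset D}m_j\delta(f_j)+\langle n_s\rangle.\tag{3.1}$$
In cases 1 and 2 the fibre is reduced, so $H=0$.

*Case 1.* Apply Lemmas 1.2 and 3.1 with $\alpha=f_0$ and $\beta=f_1$. We get
$$d/h\ge\langle\kappa e_s+\max(0,1-e_s)\rangle\ge\kappa.$$

*Case 2.* At each $s$ we have $c_0\cdot c_1=c_2\cdot c_3=2$, and the other intersection numbers are $1$.

Suppose that some $f_j$ is constant. Let $U$ be the sum of the components on which $\bar f$ equals that constant, and let $V=Z-U\neq0$. Then $U\cdot V\ge4$ at each $s$, and Lemma 1.1 gives $d/h\ge4$. We may therefore assume that all $\delta(f_j)\ge1/5$.

If $f_0\ne f_1$, Lemma 1.1 with $U=c_0$ and $V=c_1$ gives $\delta(f_0)+\delta(f_1)+\langle n_s\rangle\ge2$. Hence $d/h\ge2+2/5$. The same holds if $f_2\ne f_3$. Finally, if $f_0=f_1=\alpha$ and $f_2=f_3=\beta$, then Lemmas 1.2 and 3.1 give
$$2\delta(\alpha)+2\delta(\beta)+\langle n_s\rangle\ge\langle\tfrac65e_s+\max(0,4-2e_s)\rangle\ge\tfrac{12}5.\tag{3.2}$$

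*Case 3.* Here
$$Z=c_0+c_1+2c_2+2c_3+c_4+c_5.$$
At each $s$ we have $c_0\cdot c_1=8$ and $c_0\cdot c_2=c_1\cdot c_2=2$. From $c_j\cdot Z=0$ we get $c_2^2=c_3^2=-4h$. So $-H^2/h$ equals $0,4,4,6$ for $H=0,\ c_2,\ c_3,\ c_2+c_3$ respectively.

Assume that $d<8h$. If $f_0\neq f_1$, Lemma 1.1 gives $\delta(f_0)+\delta(f_1)+\langle n_s\rangle\ge8$, which contradicts (3.1). So $f_0=f_1=:\alpha$. If $c_2\subset D$ and $f_2\ne\alpha$, Lemma 1.1 with $U=c_0+c_1$ and $V=2c_2$ gives
$$2\delta(\alpha)+2\delta(f_2)+\langle n_s\rangle\ge8,$$
which is again a contradiction. Hence $f_j=\alpha$ on all left components of $D$. Likewise $f_j$ equals one function $\beta$ on all right components of $D$.

We now apply Lemmas 1.2 and 3.1 to the reduced left and right parts of $D$.

- If $H=c_2+c_3$, then (3.2) gives $d/h\ge6+12/5$.
- If $H=c_2$ and $\alpha\ne\beta\circ F$, then
$$d/h\ge4+2\delta(\alpha)+4\delta(\beta)+\langle n_s\rangle\ge4+\langle2e_s+\max(0,6-3e_s)\rangle\ge8.$$
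The case $H=c_3$, $\beta\neq\alpha\circ F'$ is the mirror image.
- If $H=0$, $\alpha\ne\beta\circ F$ and $\beta\ne\alpha\circ F'$, then
$$d/h\ge4\delta(\alpha)+4\delta(\beta)+\langle n_s\rangle\ge\langle\tfrac83e_s+\max(0,9-3e_s)\rangle\ge8.$$

Call $f$ *exceptional* if it is regular along $c_0,c_1,c_3,c_4,c_5$ and
$$f_3=f_4=f_5=\beta,\qquad f_0=f_1=\beta\circ F,$$
with $\beta$ non-constant and finite at the supersingular points. We have proved the following.

$(*)$ *After a general substitution, a normalized function of degree less than $8h$ on $Y_5$ is exceptional, or satisfies the mirror image of this condition.*

Lemma 5.1, whose proof uses $(*)$, shows that no exceptional function has degree less than $8h$. This finishes the proof. $\square$

**Theorem 3.3.** *Let $\Gamma\subset PSL_2(\mathbb Z)$ have index $\mu$ and contain the image of $\Gamma_0(p^r)\cap\Gamma(m)$, where $p\nmid m$. If $X_\Gamma$ is $d$-gonal over $\mathbb C$, then*
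$$\mu\le\begin{cases}12\,\dfrac{p^2+1}{p-1}\,d&\text{if }r=1,\\[4pt] 60d&\text{if }p^r=8,\\ 72d&\text{if }p^r=32.\end{cases}$$

*Proof.* We may assume $m\ge3$. The map $\tau\mapsto m\tau$ makes the curve of $\Gamma_0(p^r)\cap\Gamma_1(m^2)$ a covering of $X_\Gamma$, whose degree is the ratio of the indices. Pulling back a function therefore preserves $\mu/d$. So it suffices to treat the curves $Y_r$.

The gonality does not depend on the algebraically closed field of characteristic zero. The index of $Y_r$ is $12p^{r-1}(p+1)h/(p-1)$, which is $144h$ for $p^r=8$ and $576h$ for $p^r=32$. Now apply Proposition 3.2. $\square$

This gives (0.1). If $144\nmid N$, we use $p^r=8$ or $3$. If $576\nmid N$, we use $32$ or $3$. If $14400\nmid N$, we use $32$, $3$ or $5$. The next proposition completes the proof of Theorem 0.2.

**Proposition 3.4.** *If $864\mid N$, then*
$$w(\tau)=\frac{\eta(24\tau)\,\eta(36\tau)}{\eta(12\tau)\,\eta(72\tau)}$$
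*is a function of degree $\psi(N)/72$ on $X_0(N)$, defined over $\mathbb Q$.*

*Proof.* We use Ligozat's criterion [Li]. A product $\prod_{a\mid M}\eta(a\tau)^{r_a}$ with $\sum r_a=0$ is a function on $X_0(M)_{\mathbb Q}$ if $24$ divides $\sum ar_a$ and $\sum(M/a)r_a$, and $\prod a^{r_a}$ is a square. Its order at a cusp of denominator $c\mid M$ is
$$\frac M{24}\sum_a\frac{\gcd(a,c)^2\,r_a}{\gcd(c,M/c)\,ac}.$$
For $w$ and $M=864$ both sums equal $-24$, and the product equals $1$. Also $w^{12}(\tau)=g(12\tau)$, where
$$g=\left(\frac{\eta(2\tau)\eta(3\tau)}{\eta(\tau)\eta(6\tau)}\right)^{12}.$$
On $X_0(6)$ the function $g$ has orders $-1,1,1,-1$ at the four cusps, so it has degree $2$. The map $X_0(N)\to X_0(6)$ given by $\tau\mapsto12\tau$ has degree $\psi(N)/12$. Hence $12\deg w=\psi(N)/6$. $\square$

**Corollary 3.5.** *For every $N$, if $X_0(N)_{\mathbb C}$ is $d$-gonal, then $N<60d$.*

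*Proof.* If $N>1$ and $144\nmid N$, then $N<\psi(N)\le60d$. If $144\mid N$, then $2N\le\psi(N)\le800d/7$ by [A]. $\square$

**Remark 3.6.** The constant in Corollary 3.5 cannot be lowered below $311/6>51$. Indeed, the Fricke quotient of $X_0(311)$ has genus $4$, so $X_0(311)_{\mathbb C}$ has gonality at most $6$. In Theorem 3.3 the constant $60$ is attained by $X(5)$, and the constant $72$ by $X_0(864)$.

## §4 Bounding isogenies and torsion

Let $C$ be a smooth projective $d$-gonal curve over $\mathbb C$. Let $E$ be an elliptic curve over $\mathbb C(C)$ with non-constant $j$-invariant.

**Theorem 4.1.**

1. *If $E$ has a cyclic subgroup of order $N$ defined over $\mathbb C(C)$, then $N<60d$ and (0.1) holds.*
2. *If $E$ has a rational point of order $N\ge3$ and $12\nmid N$, then $N^2\prod_{p\mid N}(1-p^{-2})\le120d$.*

*Proof.* The subgroup defines a non-constant map $C\to X_0(N)$, and the point defines one to $X_1(N)$. A curve dominated by a $d$-gonal curve has gonality at most $d$ [N-S, Lemma 1.3]. So assertion 1 follows from Theorem 0.2 and Corollary 3.5.

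If $12\nmid N$, then $\Gamma_1(N)$ satisfies the hypothesis of Theorem 3.3 with $p^r=2$ or $3$. The index of its image in $PSL_2(\mathbb Z)$ is $\frac12N^2\prod_{p\mid N}(1-p^{-2})$. This gives assertion 2. $\square$

## §5 A lemma on exceptional functions

In this section $p=2$ and $r=5$. We prove the lemma used in Proposition 3.2.

**Lemma 5.1.** *An exceptional function on $Y_5$ has degree at least $8h$.*

*Proof.* Suppose that $f$ is exceptional of degree $d<8h$, and put $\alpha=\beta\circ F$. General substitutions preserve this hypothesis. We may assume that $i=\sqrt{-1}\in K$. Put $\pi=1+i$, and normalize valuations by $\operatorname{val}(2)=1$. From now on $D$ denotes $Z-2c_2$, whether or not $f$ is regular along $c_2$.

**Step 1. The two sheets along $c_2$.** A non-cuspidal point of $\mathcal Y_5$ gives a chain $E_0\to\dots\to E_5$ of $2$-isogenies. Forgetting $E_0$, and then $E_1$, gives double coverings $\mathcal Y_5\to\mathcal Y_4\to\mathcal Y_3$ which commute with $y$.

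Write $c_j'$ for the components of $\mathcal Y_4$. The components above $c_0'$ are $c_0,c_1$, and the only one above $c_1'$ is $c_2$. The components $c_0',c_1'$ are those above the $0$-th component of $\mathcal Y_3$. The covering involutions extend to these normal models. They exchange $c_0$ with $c_1$, and $c_0'$ with $c_1'$, respectively. Both fix the supersingular points.

The fibre of $Y_5\to Y_3$ over $(E_2,P,G)$ is the set of cyclic subgroups of order $4$ in $E_2$ complementary to $G[4]$. It is a torsor under
$$\operatorname{Hom}(E_2[4]/G[4],\,G[4])\cong G[4]^{\otimes2}\otimes\mu_4^{-1}.$$
The units of $\mathbb Z/4$ have square $1$, so this group is constant over $K_0(i)$. Hence $Y_5\to Y_3$ is cyclic of degree $4$ over $K_0(i)$. Let $\sigma$ generate its group. Then $Y_4=Y_5/\sigma^2$.

Let $\mathcal K$ be the completion of $K(X)$ along $\mathcal X_k$. Through $y$, the component $c_0$ defines an embedding $\iota_0:K(Y_5)\to\mathcal K$ over $K(X)$. Put $\iota_b(g)=\iota_0(g\circ\sigma^b)$. These four embeddings give all valuations above the $0$-th component of $\mathcal Y_3$. As $\iota_2$ belongs to $c_1$, the valuations centred on $c_2$ are those of $\iota_1$ and $\iota_3$. We write $g^+=\iota_1g$ and $g^-=\iota_3g$.

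Over $W$, the completed local ring of $\mathcal Y_5$ along $c_2$ is a ramified quadratic extension of that of $\mathcal X$. We have just seen that its fraction field splits after adjoining $i$. The ring is therefore obtained by adjoining the uniformizer $1+i$. It follows that
$$g\text{ is regular along }c_2\iff g^+,g^-\text{ are integral and }g^+\equiv g^-\pmod 2.\tag{5.1}$$
In this ring a local equation $t$ of $c_2$ on $\mathcal Y_5$ is $1+i$ times a unit. Hence $t^-/t^+\equiv i\pmod2$, that is,
$$1-t^-/t^+\equiv\pi\pmod 2.\tag{5.2}$$

The component $c_5$ is the only one of degree $32$ under $y$, and $y$ is purely inseparable on it. So $\sigma$ fixes its valuation and acts trivially on its residue field. Thus $f\circ\sigma$ has reduction $\beta$ on $c_5$, and $(*)$ applies to it.

In the mirror case of $(*)$, the reduction of $f\circ\sigma$ on $c_2$ would have degree $\frac12\deg\beta$. But this reduction is $\alpha$, of degree $2\deg\beta$. So $f\circ\sigma$ is exceptional, with the same $\beta$. We conclude that *all four $\iota_bf$ are integral with reduction $\alpha$*.

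For $b=0,1$ put
$$\Delta_b=\iota_bf-\iota_{b+2}f,\qquad\rho_b=\operatorname{val}(\Delta_b)\in(0,\infty].$$
If $\rho_b\le1/2$, choose $\lambda_b\in O$ of valuation $\rho_b$, taking $\lambda_b=\pi$ when $\rho_b=1/2$. Let $\bar\Delta_b\in k(X)^\times$ be the reduction of $\Delta_b/\lambda_b$, and let $o_{b,s}$ be its order at $y(s)$. Replacing $f$ by $f\circ\sigma$ exchanges the indices $b=0$ and $b=1$.

**Step 2. Counting poles.** Let $d_0$, $d_1$ and $d_*$ be the numbers of poles of $f$ which specialize to points outside $S$ of $c_0\cup c_1$, of $c_2$, and of $c_3\cup c_4\cup c_5$, respectively. Let $\nu_s$ be the number specializing to $s$. All poles are counted with multiplicity, so
$$d=d_0+d_1+d_*+\sum_s\nu_s.$$
Since $\sigma$ induces the involution of $Y_4$, replacing $f$ by $f\circ\sigma$ exchanges $d_0$ and $d_1$.

Let $I_P$ be the ideal, at $P\in Z$, of the closure of the polar divisor in $\mathcal Y_O$. This closure is flat over $O$. So the colength of the reduction of $I_P$ is the number of poles specializing to $P$.

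If $P\notin c_2$, then $I_Pf\subset\mathcal O_{\mathcal Y_O,P}$, because this holds in codimension one and $\mathcal Y_O$ is Cohen–Macaulay. The remark after Lemma 1.1 now gives
$$d_0,\ d_1\ge2\deg\alpha=4\deg\beta,\qquad d_*\ge4\deg\beta.\tag{5.3}$$

At most $d_0$ poles of $f-f\circ\sigma^2$ specialize to $c_0\setminus S$, where $\mathcal Y_O$ is smooth. So $\bar\Delta_0$, when defined, has at most $d_0$ poles outside the supersingular points. By symmetry,
$$d_b\ge\sum_so_{b,s}\qquad\text{if }\rho_b\le1/2.\tag{5.4}$$

**Step 3. A local expansion.** Fix $s\in S$. Choose the parameters so that $c_2$ is given by $t=x-y^2$. By the regularity of $\mathcal Y_5$, the completed local ring of $\mathcal Y_O$ at $s$ is
$$A=O[[x,y]]/(t^2\zeta-2),$$
where $\zeta\in W[[x,y]]$ reduces to an equation $\bar\zeta$ of $D$. Note that $\operatorname{ord}_{c_2}\bar\zeta=8$. The maps $g\mapsto g^\pm$ extend to $A$, with values in the $\varpi$-adic completion of $O[[y]][1/y]$, and the congruences of Step 1 persist.

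If $\rho_1\ge1/2$, define $f^\flat\in Q(D+c_2)$ by
$$f^\flat=\bar f\ \text{ on }D,\qquad f^\flat=\alpha-\overline{\Delta_1/\pi}\ \text{ on }c_2 .$$

**Claim.** *Let $a\in I_sA$. If $\rho_1<1/2$, then $\operatorname{ord}_{c_2}(\bar a\bar\Delta_1)\ge8$. If $\rho_1\ge1/2$, then $\bar af^\flat\in\mathcal O_{D+c_2}$.*

Put $g=af$. By (5.1), $2f$ is regular along $c_2$. Hence $t^2g$ is regular in codimension one, and so lies in $A$. Write $t^2g=g_0+g_1t+g_2t^2$, with $g_0,g_1\in O[[y]]$ and $g_2\in A$. Then
$$g=g_2+\frac{g_0+g_1t}{t^2}=g_2+\zeta\,\frac{g_0+g_1t}2.$$
The $g^\pm$ are integral and the $\zeta^\pm$ are units, so
$$g_0+g_1t^\pm\equiv0\pmod2.\tag{5.5}$$
Subtract the expressions for $g^+$ and $g^-$. Using (5.5), and (5.1) for $a$, $g_2$ and $\zeta$, we get
$$a^+\Delta_1\equiv\varepsilon g_1\pmod2,\qquad\varepsilon=\frac{1-t^-/t^+}{t^+}.\tag{5.6}$$
By (5.2), $\varepsilon$ is a unit with the same reduction as $\pi/t^+$. In particular $\bar\varepsilon^{\,2}=\bar\zeta$ on $c_2$.

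Suppose $\rho_1<1/2$. By (5.6), $\lambda_1$ divides $g_1$ and $\bar a\bar\Delta_1=\bar\varepsilon\cdot\overline{g_1/\lambda_1}$. Since $\operatorname{val}(\pi\lambda_1)<1$, (5.5) shows that $g_0/(\pi\lambda_1)$ lies in $O[[y]]$ and has reduction $\overline{g_1/\lambda_1}\big/\bar\varepsilon$. Therefore $\bar a\bar\Delta_1\in\bar\varepsilon^{\,2}k[[y]]$, which is the first assertion.

Suppose $\rho_1\ge1/2$. Then $\pi\mid g_1$ by (5.6), and $2\mid g_0$ by (5.5). So $g$ reduces to $\bar g_2$ on $D$. On $c_2$ we have
$$\bar a\alpha=\overline{g^+}=\bar g_2+\bar\zeta\cdot\overline{g_0/2}+\bar\varepsilon\cdot\overline{g_1/\pi}.$$
By (5.6) the last term is $\bar a\cdot\overline{\Delta_1/\pi}$. Hence $\bar af^\flat=\bar g_2+\bar\zeta\cdot\overline{g_0/2}$ on all of $D+c_2$. This proves the claim.

For the last two steps, let $u,v\in R=k[[x,y]]$ be equations of $c_0+c_1$ and of $c_3+c_4+c_5$. Both lie in $\mathfrak a=(x^2,y^3)$, and comparing colengths gives $(u,v)=\mathfrak a$. On $c_2$ they have orders $4$ and $3$. Put
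$$\xi=\beta(x)-\alpha(y)=\beta(x)-\beta(y^2),$$
and let $e_s\ge1$ be its order.

**Step 4. The case where some $\rho_b>1/2$.** We may assume that $b=1$. Then $f^\flat$ equals $\alpha(y)$ on $c_0+c_1+c_2$, and equals $\beta(x)$ on $c_2+c_3+c_4+c_5$.

Let $J\subset R$ be the ideal of colength $\nu_s$ obtained by reducing $I_s$. By the claim, $J\xi\subset(tu,tv)$. So $J\cdot(\xi/t)\subset\mathfrak a$. If $\beta=\sum\beta_jx^j$, then
$$\xi/t\equiv\beta_1+\beta_2t+\beta_3ty^2\pmod{\mathfrak a},\qquad R/\mathfrak a=k[t,y]/(t^2,y^3).$$
Thus $\nu_s\ge6$ if $e_s=1$, and $\nu_s\ge1$ if $e_s=3$.

If $e_s=2$, then $J\subset(t,y^3)$. We show that the inclusion is strict, so that $\nu_s\ge4$. Suppose $J=(t,y^3)$. Then $tf^\flat$ is regular and vanishes on $c_2$, so it equals $t\varphi$ for some $\varphi\in R$. Hence $f^\flat=\varphi$ on $D$. The regular function $y^3(f^\flat-\varphi)$ is then a multiple of $\bar\zeta$, and so
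$$\operatorname{ord}_{c_2}(\varphi-\alpha(y))\ge5.$$
On the other hand $\varphi-\alpha(y)=u\varphi'$ for some $\varphi'\in R$. On $c_5$ the left side equals $\xi$, and both $\xi$ and $u$ have order $2$ there. So $\varphi'$ is a unit and $\operatorname{ord}_{c_2}(\varphi-\alpha(y))=4$, a contradiction.

Now (5.3) and Lemma 3.1 give
$$d/h\ge12\,\delta(\beta)+\langle\nu_s\rangle\ge\langle\tfrac{12}5e_s+\nu_s\rangle.$$
For $e_s=1,2,3$ and $e_s\ge4$, the quantity averaged is at least $\frac{42}5,\frac{44}5,\frac{41}5,\frac{48}5$ respectively. This contradicts $d<8h$.

**Step 5. The case $\rho_0,\rho_1\le1/2$.** Let $z,y$ be the parameters of $\mathcal Y_4$ at the image of $s$, so that $z$ is a parameter for $E_1$. On $c_3,c_4,c_5$ the isogeny $E_0\to E_1$ is the Frobenius. So on these three branches $z$ is one and the same power series in $x^2$, without constant term. Hence
$$z\in(x^2,v)=\mathfrak a.\tag{5.7}$$

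Let $I'$ be the inverse image of $I_sA$ in the completed local ring of $\mathcal Y_4\otimes O$. The quotient by $I'$ embeds in $A/I_sA$, so it is free of rank at most $\nu_s$ over $O$. The reduction of $I'$ therefore gives an ideal $J'\subset k[[z,y]]$ of colength at most $\nu_s$.

For $b=0,1$, let $J_b'$ be generated by $J'$ and the equation of $c_b'$, and let $\ell_b$ be its colength. The ideal $J_0'\cap J_1'$ contains $J'$. The ideal $J_0'+J_1'$ has colength at most the local intersection number of $c_0'$ and $c_1'$, which is $4$. Hence
$$\ell_0,\ \ell_1\le\nu_s,\qquad\ell_0+\ell_1\le\nu_s+4.\tag{5.8}$$

We assert that
$$o_{b,s}\ge\min(4,\,7-\ell_b).\tag{5.9}$$
Replacing $f$ by $f\circ\sigma$ exchanges $\ell_0$ and $\ell_1$, so we may take $b=1$. Choose $a\in I'$ whose reduction has order $\ell_1$ on $c_1'$, and hence on $c_2$. If $\rho_1<1/2$, the claim gives $o_{1,s}\ge8-\ell_1$.

Let $\rho_1=1/2$, and let $\varphi\in R$ represent $\bar af^\flat$. As in Lemma 1.1, we have $\bar a\xi\in\mathfrak a$. More precisely, we can write
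$$\bar a\xi=ua_1+va_2\quad\text{with}\quad\operatorname{ord}_{c_2}a_1\ge\ell_1.$$
To see this, distinguish two cases.

- If $e_s\ge2$, then $\xi\in(u,v)$. We multiply an expression for $\xi$ by $\bar a$.
- If $e_s=1$, then by (5.7) $\bar a$ is congruent modulo $\mathfrak a$ to a series in $y$. The coefficient of $x$ in $\bar a\xi$ shows that this series is divisible by $y^3$. So $\bar a=ua'+va''$. We take $a_1=a'\xi$, which vanishes on $c_2$.

The element $\varphi-\bar a\alpha(y)-ua_1$ vanishes on $c_0,c_1,c_3,c_4,c_5$. It is thus a multiple of $uv$, and has order at least $7$ on $c_2$. On $c_2$ it equals $-\bar a\bar\Delta_1-ua_1$. Therefore $\ell_1+o_{1,s}\ge\min(4+\ell_1,7)$, which is (5.9).

By (5.8) and (5.9), $o_{0,s}+o_{1,s}+\nu_s\ge8$ for every $s$. Summing over $S$ and using (5.4), we get
$$d\ge d_0+d_1+\sum_s\nu_s\ge8h.$$
This contradiction proves the lemma. $\square$
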